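# Comparing Tutte Polynomials of Graphs of Different Sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons asked whether $T_G(x,y)^{1/|G|}\ge T_H(x,y)^{1/|H|}$ for all $x,y\ge1$ when the graph $G$ dominates the graph $H$. We prove this when $(x-1)(y-1)\ge1$, and show that below this curve the answer is governed by edge correlations. In particular, the inequality for the number of forests is equivalent to the negative-correlation conjecture of Kahn and Winkler. The inequality is false for connected spanning subgraphs and for acyclic orientations. The corresponding inequality for return probabilities is false at every positive time.

*Mathematics Subject Classification.* Primary 05C31, 60C05. Secondary 05C81, 82B20.

*Key words.* Domination, Tutte polynomial, forests, Rayleigh monotonicity, random walks.

## 1. Introduction

Suppose that one graph looks larger than another from a typical vertex. Which quantities, counted per vertex, must then be larger as well?

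Lyons (2017) made this question precise. Graphs will be finite and, unless we say otherwise, connected. Multiple edges are allowed, and $|G|$ denotes the number of vertices. We say that $G$ **dominates** $H$, written $G\succcurlyeq H$, if a uniform vertex $X$ of $G$ and a uniform vertex $Y$ of $H$ can be coupled so that there is always an isomorphism of $H$ onto a subgraph of $G$ taking $Y$ to $X$. This forces $|G|\ge|H|$.

Lyons conjectured that domination increases the normalized number of spanning trees. He proved this when one of the graphs is transitive and when $H$ fractionally tiles $G$. He then proposed a much more general inequality. For a set $A$ of edges of $G$, let $k(A)$ be the number of components of $(V(G),A)$, and let $n(A):=|A|-|G|+k(A)$. Throughout, we write
$$\xi:=x-1,\qquad \eta:=y-1,\qquad q:=\xi\eta .$$
The **Tutte polynomial** is
$$T_G(x,y):=\sum_{A\subseteq E(G)}\xi^{k(A)-1}\eta^{n(A)}. \tag{1.1}$$
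At $(1,1)$, $(2,1)$, $(1,2)$ and $(2,0)$, it counts spanning trees, forests, connected spanning subgraphs and acyclic orientations, respectively. The proposal was that $G\succcurlyeq H$ implies
$$T_G(x,y)^{1/|G|}\ge T_H(x,y)^{1/|H|} \tag{1.2}$$
for all $x,y\ge1$. Random tests suggested even that $T_G(x+1,y+1)^{|H|}-T_H(x+1,y+1)^{|G|}$ has non-negative coefficients. Lyons also asked about acyclic orientations.

We show that (1.2) is really a question about correlations. For $x,y\ge1$, let $\mathbf P_{x,y}$ be the probability measure on edge sets that is proportional to the terms of (1.1). When $x,y>1$, this is the random-cluster measure with parameters $p=1-1/y$ and $q$. Say that **negative correlation holds at** $(x,y)$ if
$$\mathbf P_{x,y}[e,f\in A]\le \mathbf P_{x,y}[e\in A]\,\mathbf P_{x,y}[f\in A]$$
for every graph and all distinct edges $e,f$.

**Theorem 1.1.** *Let $x,y\ge1$.*

(i) *If $q\ge1$, then (1.2) holds whenever $G\succcurlyeq H$.*

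(ii) *If $q<1$ and (1.2) holds whenever $G\succcurlyeq H$, then negative correlation holds at $(x,y)$. The converse is true when $x\ge2$.*

Negative correlation at $(2,1)$ is a well-known conjecture of Kahn (2000) and Winkler. Grimmett and Winkler (2004) extended it to connected subgraphs and to $q<1$; see also Pemantle (2000). It is known for series-parallel graphs (Wagner 2008), complete graphs (Gupta 2026) and complete bipartite graphs (Cao and Fu 2026). For recent work on $q<1$, see Çiçeksiz and Ravichandran (2026) and Tang and Zhang (2026).

**Corollary 1.2.** *Domination increases the normalized number of forests for all pairs of graphs iff the Kahn–Winkler conjecture is true.*

Elsewhere in the quadrant, (1.2) fails, and by an arbitrarily large factor.

**Theorem 1.3.** *There is $q_0>0$ with the following property. Suppose that $x\ge1$, $y>1$ and $q<q_0$, or that $(x,y)=(2,0)$. Then for every $\epsilon>0$, there are simple graphs $G\succcurlyeq H$ with*
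$$|G|=2|H|\qquad\text{and}\qquad T_G(x,y)<\epsilon\,T_H(x,y)^2 .$$

Thus the coefficientwise inequality is false. Moreover, (1.2) fails at $(1,y)$ for every $y>1$, arbitrarily close to the point that counts spanning trees.

The second main question of Lyons (2017) concerns continuous-time random walk that crosses each edge at rate 1. Let $p_t(v;G)$ be its return probability. He proved that the average return probability of $G$ is at most that of $H$ when $H$ fractionally tiles $G$, and he extended this to infinite random graphs in Lyons (2018). He asked whether domination suffices.

**Theorem 1.4.** *For every $t>0$, there are simple graphs $G\succcurlyeq H$ with*
$$\frac1{|G|}\sum_{v\in V(G)}p_t(v;G)>\frac1{|H|}\sum_{v\in V(H)}p_t(v;H).$$

Our main tool is a construction, which we call sliding, that turns any failure of Rayleigh monotonicity into a failure of (1.2). It is given in Section 4. Section 5 supplies the failures of monotonicity needed for Theorem 1.3.

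The positive results in Section 3 write $\log T_G$ as a sum of monotone functions of rooted graphs. This is the strategy used for tree entropy by Lyons (2010). The random orderings that we use for it are familiar from entropy theory (Kieffer 1975).

We do not settle (1.2) on the line $y=1$, which includes the spanning-tree conjecture itself, nor for $q_0\le q<1$.

## 2. Effective Conductance

From now on, **either $x,y\ge1$, or $(x,y)=(2,0)$ and graphs have no loops**.

Let $\Gamma$ be a graph with two distinct **terminals** $u,v$. Write $u\leftrightarrow v$ if they are connected in $A$, and put
$$P:=\sum_{A:\,u\leftrightarrow v}\xi^{k(A)-1}\eta^{n(A)},\qquad Q:=\sum_{A:\,u\not\leftrightarrow v}\xi^{k(A)-2}\eta^{n(A)}.$$
Let $\Gamma/uv$ be the graph with $u$ and $v$ identified, keeping any loops that result. Then
$$T_\Gamma=P+\xi Q,\qquad T_{\Gamma/uv}=\eta P+Q. \tag{2.1}$$
Both $P$ and $Q$ are positive. This is clear for $x,y\ge1$. At $(2,0)$, by Stanley (1973), $P+Q$ counts the acyclic orientations, and $Q-P$ counts those in which neither terminal can be reached from the other. Hence $P$ counts those with a directed path from $u$ to $v$, and $0<P\le Q$.

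Define the **conductance** of $\Gamma$ by $\gamma(\Gamma):=P/Q$. A single edge has conductance 1, and at $(1,1)$ we recover the usual effective conductance. The rules for parallel and series composition are, respectively,
$$\gamma=\gamma_1+\gamma_2+\eta\gamma_1\gamma_2,\qquad \frac1\gamma=\frac1{\gamma_1}+\frac1{\gamma_2}+\frac{\xi}{\gamma_1\gamma_2}; \tag{2.2}$$
see Sokal (2005). Thus $1+\eta\gamma$ is multiplicative in parallel, and $1+\xi/\gamma$ is multiplicative in series.

Recall that $T$ is multiplicative over graphs glued at one vertex, and that a bridge contributes a factor $x$. If $u$ and $v$ are joined by a path of length at most $\ell$, where $\ell\ge2$, then adding an edge $uv$ gives
$$T_{\Gamma+uv}=T_\Gamma+T_{\Gamma/uv}\le(y+\ell)\,T_\Gamma. \tag{2.3}$$
At $(2,0)$, this follows from $Q-P\le Q+P$. For $x,y\ge1$, it suffices to show that $Q\le\ell\,T_\Gamma$. Given $A$ with $u\not\leftrightarrow v$, add the first edge of the path that leaves the component of $u$. This map is at most $\ell$-to-1, and it sends each term of $Q$ to an equal term of $T_\Gamma$.

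For the rest of this section, let $x,y\ge1$. Call $(x,y)$ a **Rayleigh point** if adding an edge between two vertices of a graph never decreases its conductance.

**Lemma 2.1.**

(a) *At a Rayleigh point, conductance does not decrease on passing to a supergraph, nor on identifying vertices while keeping the terminals distinct.*

(b) *If $q\ge1$, then $(x,y)$ is a Rayleigh point.*

(c) *If $q<1$, then $(x,y)$ is a Rayleigh point iff negative correlation holds at $(x,y)$.*

*Proof.* Loops and pendant edges do not change $\gamma$, and an edge joining the terminals increases it. Let $f$ be any other new edge. Let $P',Q'$ be the sums for $\Gamma$ with the endpoints of $f$ identified. The sums for $\Gamma+f$ are $P+P'$ and $Q+Q'$. Hence adding $f$ decreases $\gamma$ iff $PQ'>QP'$, that is, iff identifying its endpoints does. This proves (a).

When $q\ge1$, increasing events are positively correlated (Grimmett 2006, Theorem 3.8). Apply this in $\Gamma+f$ to $\{u\leftrightarrow v\}$ and $\{f\in A\}$. We find that adding $f$ does not decrease $\mathbf P_{x,y}[u\leftrightarrow v]=\gamma/(\gamma+\xi)$, which proves (b).

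For (c), let $e:=uv$ and consider $\Gamma+e+f$. Let $Z^{ij}$ be the total weight of the sets $A$ with $\mathbf 1_{e\in A}=i$ and $\mathbf 1_{f\in A}=j$. By (2.1),
$$Z^{00}Z^{11}-Z^{10}Z^{01}=(1-q)(PQ'-QP'). \tag{2.4}$$
The left-hand side has the sign of the covariance of $e$ and $f$. It remains to consider pairs of edges that do not arise in this way. A loop or a bridge is independent of all other edges. If $e$ and $f$ are parallel or form a cut, then (2.4) holds with $Q'=0$ or $P=0$, so their covariance is not positive. ∎

We may also give each edge $g$ a conductance $c_g>0$, which multiplies the weight of each set containing $g$ by $c_g$. Replacing $g$ by a two-terminal graph of conductance $c_g$ has the same effect on the other edges. By (2.2), the conductances of bundles of parallel paths of length at least 2 are dense in $(0,\infty)$. Therefore, if two edges are positively correlated in some weighted graph, then two edges are positively correlated in some unweighted simple graph.

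## 3. Rayleigh Points

Suppose that $\psi$ is a function of rooted graphs such that $\psi(H,u)\le\psi(G,v)$ whenever $(H,u)$ embeds in $(G,v)$. Taking expectations in the definition of domination shows that $G\succcurlyeq H$ implies
$$\frac1{|H|}\sum_u\psi(H,u)\le\frac1{|G|}\sum_v\psi(G,v).$$
We construct such a function on each side of the curve $q=1$.

**Proposition 3.1.** *If $x,y\ge1$, $q\ge1$ and $G\succcurlyeq H$, then $(xT_G)^{1/|G|}\ge(xT_H)^{1/|H|}$.*

*Proof.* For a possibly disconnected graph $\Gamma$, let $\Phi(\Gamma)$ be the product of $xT_C$ over its components $C$. For a new edge $g$, put
$$D(\Gamma,g):=\log\Phi(\Gamma+g)-\log\Phi(\Gamma).$$
This is $0$ if $g$ joins two components, and $\log y$ if $g$ is a loop. Otherwise, (2.1) and (2.3) give
$$D(\Gamma,g)=\log\Bigl(1+\frac{1+\eta\gamma}{\xi+\gamma}\Bigr),$$
where $\gamma$ is the conductance between the endpoints of $g$ in their component. Since $q\ge1$, this is non-decreasing in $\gamma$. By Lemma 2.1, $D(\Gamma,g)$ is therefore non-negative and non-decreasing in $\Gamma$.

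Give the edges of $G$ independent uniform labels. Let $G_{<g}$ be the spanning subgraph formed by the edges whose labels are less than that of $g$. Put
$$\psi(G,v):=\log x+\frac12\sum_{g\ni v}\mathbf E\,D(G_{<g},g),$$
where loops are counted twice. Adding the edges in order shows that $\sum_v\psi(G,v)=\log(xT_G)$. Using the same labels on a subgraph shows that $\psi$ is monotone. ∎

**Proposition 3.2.** *If $(x,y)$ is a Rayleigh point with $x>1$ and $q\le1$, and if $G\succcurlyeq H$, then $(\xi T_G)^{1/|G|}\ge(\xi T_H)^{1/|H|}$.*

*Proof.* For $v\notin W\subset V(G)$, let $G/W$ be the graph with $W$ identified to one vertex, keeping loops. Let $\gamma_G(v,W)$ be the conductance between $v$ and $W$ in this graph, with $\gamma_G(v,\emptyset):=0$. Put
$$\rho_G(v,W):=\frac{\xi+\gamma_G(v,W)}{1+\eta\,\gamma_G(v,W)} .$$
By (2.1), this equals $T_{G/W}/T_{G/(W\cup\{v\})}$ when $W\ne\emptyset$. It equals $\xi$ when $W=\emptyset$.

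Order the vertices by independent uniform labels, and let $W_v$ be the set of vertices that precede $v$. The product of the ratios telescopes:
$$\prod_v\rho_G(v,W_v)=\xi\,T_G\,y^{-|E(G)|}.$$
Hence $\log(\xi T_G)=\sum_v\psi(G,v)$, where
$$\psi(G,v):=\tfrac12\deg_G(v)\log y+\mathbf E\log\rho_G(v,W_v).$$
If $v\in V(H)$ and $H\subseteq G$, then $\gamma_H(v,W\cap V(H))\le\gamma_G(v,W)$ by Lemma 2.1(a). Since $q\le1$, the ratio $\rho$ is non-decreasing in $\gamma$. Thus $\psi$ is monotone. ∎

Because $|G|\ge|H|$, an inequality $(cT_G)^{1/|G|}\ge(cT_H)^{1/|H|}$ with $c\ge1$ implies (1.2). This proves Theorem 1.1(i) and the converse in Theorem 1.1(ii).

## 4. Sliding

In this section, we assume that $q<1$, that $(x,y)\ne(1,1)$, and that

$(*)$ there are graphs $\Lambda\subset\Lambda^+$, with the same vertices and terminals, such that $\gamma(\Lambda^+)<\gamma(\Lambda)$.

If $\Lambda^+$ is simple and its terminals are not adjacent, then every graph constructed below is simple.

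We first show that one decrease, however small, makes conductance oscillate as often as we like. The first step of the proof is series-parallel amplification, an idea due to Moore and Shannon (1956).

**Lemma 4.1.** *There are constants $0<a<b$ with the following property. For every $k$ and $\delta>0$, there are graphs $\Gamma_1\subset\cdots\subset\Gamma_k$, with the same vertices and terminals, such that the terminals are joined by a path of length 2 and*
$$|\gamma(\Gamma_i)-a|<\delta\ \text{ for odd } i,\qquad|\gamma(\Gamma_i)-b|<\delta\ \text{ for even } i.$$

*Proof.* We construct pairs $\Lambda_m\subset\Lambda_m^+$ such that $\gamma(\Lambda_m)$ tends to a positive limit and $\gamma(\Lambda_m^+)\to0$.

Suppose that $x>1$. Put $m$ copies of $\Lambda$ in series, and likewise for $\Lambda^+$. By (2.2), the resulting conductances satisfy $\alpha_m\to0$ and $\alpha_m^+/\alpha_m\to0$. Now put $\lceil1/\alpha_m\rceil$ copies of each in parallel. The conductances tend to $(e^\eta-1)/\eta$ and $0$, where the former is read as 1 if $\eta=0$.

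Suppose instead that $x=1<y$. Putting $m$ copies in parallel gives $\alpha_m\to\infty$ and $\alpha_m^+/\alpha_m\to0$. Putting $\lceil\alpha_m\rceil$ copies of these in series gives the limits $1$ and $0$.

Let $M_m$ be a path of length $m$, and let $M_m^+$ be this path with an edge added between its ends. Their conductances tend to $0$ and $1$. Consider the three series compositions
$$B^0:=(M_m,\Lambda_m)\ \subset\ B^1:=(M_m^+,\Lambda_m)\ \subset\ B^2:=(M_m^+,\Lambda_m^+).$$
Their conductances tend to $0$, $\beta$ and $0$, for some $\beta>0$.

Let $\Gamma_1$ consist of a path of length 2 in parallel with $k$ copies of $B^0$. Change the first copy to $B^1$ and then to $B^2$, then do the same with the second copy, and so on. This defines $\Gamma_2,\Gamma_3,\dots$. As $m\to\infty$ with $k$ fixed, their conductances alternate in the limit between
$$a:=\frac1{1+x}\qquad\text{and}\qquad b:=a+\beta(1+\eta a)>a. \qquad ∎$$

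Now take such graphs $\Gamma_1\subset\cdots\subset\Gamma_k$, with $k$ even. Start with a vertex $o$ and two disjoint copies of each $\Gamma_i$. The **left** copy has terminals $s_i,z_i$, and the **right** copy has terminals $s_i',z_i'$. Join $o$ to every $s_i$ and every $s_i'$. We complete this graph in two ways:

- $H$ is obtained by adding the edges $z_iz'_{k+1-i}$ for $1\le i\le k$;
- $H'$ is obtained by adding the edges $z_iz'_{k+2-i}$ for $2\le i\le k$.

Thus in $H'$, the right copies have slid by one place, and the two copies of $\Gamma_1$ have no partners.

Take disjoint copies of $H$ and $H'$. Let $\bar\Gamma$ be one of the copies of $\Gamma_k$ in $H$, with terminals $\bar s,\bar z$. Form $G$ by adding the three edges
$$o\bar s,\qquad z_1\bar z,\qquad z_1'\bar z,$$
where $o,z_1,z_1'$ are the vertices of $H'$. Then $|G|=2|H|$.

**Lemma 4.2.** $G\succcurlyeq H$.

*Proof.* Each vertex of $H$ has two namesakes in $G$, one in $H$ and one in $H'$. It suffices to show that some embedding of $H$ takes it to each of them, since we may then choose a namesake at random. For the namesake in $H$, use the identity.

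For the other, map $o$ and the left copies to their namesakes in $H'$. Map the right copy of $\Gamma_j$ into the right copy of $\Gamma_{j+1}$ in $H'$ for $j<k$, and map the right copy of $\Gamma_k$ to $\bar\Gamma$. For $i\ge2$, the edge $z_iz'_{k+1-i}$ goes to $z_iz'_{k+2-i}$. The edges $z_1z_k'$ and $os_k'$ go to $z_1\bar z$ and $o\bar s$. Hence this is an embedding, and it serves for $o$ and all vertices on the left. Exchanging left and right takes care of the remaining vertices. ∎

**Proposition 4.3.** *For every $\epsilon>0$, we can choose $k$ and $\delta$ so that $T_G<\epsilon\,T_H^2$.*

*Proof.* Write $P_i,Q_i,\gamma_i$ for the quantities belonging to $\Gamma_i$. The graph $H$ consists of $k$ petals glued at $o$. Each petal is a series composition of three edges, some $\Gamma_i$ and some $\Gamma_j$, with its terminals identified. Before the identification, this composition has
$$P=P_iP_j\qquad\text{and}\qquad P+\xi Q=x^3(P_i+\xi Q_i)(P_j+\xi Q_j).$$
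These are polynomial identities, so they determine $Q$ even when $\xi=0$. By (2.1), the Tutte polynomial of the petal is $Q_iQ_jL(\gamma_i,\gamma_j)$, where
$$L(\gamma,\gamma'):=(y+x+x^2)\,\gamma\gamma'+x^3(\gamma+\gamma'+\xi)>0 .$$
Direct multiplication gives
$$L(a,b)^2-L(a,a)L(b,b)=x^3(1-q)(b-a)^2>0. \tag{4.1}$$

The graph $H'$ consists of $k-1$ petals and two copies of $\Gamma_1$ attached by bridges. Each $Q_i$ occurs exactly twice in both $T_H$ and $T_{H'}$. Therefore
$$\frac{T_{H'}}{T_H}=x^2(\gamma_1+\xi)^2\,\frac{\prod_{i=2}^kL(\gamma_i,\gamma_{k+2-i})}{\prod_{i=1}^kL(\gamma_i,\gamma_{k+1-i})}.$$
Since $k$ is even, the two indices in each factor have equal parity in the numerator and opposite parity in the denominator. As $\delta\to0$, the ratio thus tends to
$$\frac{x^2(a+\xi)^2}{L(a,a)}\left(\frac{L(a,a)L(b,b)}{L(a,b)^2}\right)^{k/2}.$$
By (4.1), this tends to 0 as $k\to\infty$.

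Finally, add the three extra edges of $G$ in the order listed. The first is a bridge. The endpoints of each of the others are then within distance 6. By (2.3),
$$T_G\le x(y+6)^2\,T_H\,T_{H'},$$
and the result follows. ∎

*Proof of Theorem 1.1.* Only the first assertion of (ii) remains. The point $(1,1)$ is a Rayleigh point by the classical theory of electrical networks. At any other point with $q<1$, a failure of negative correlation gives $(*)$ by Lemma 2.1(c). Lemma 4.2 and Proposition 4.3 then contradict (1.2). ∎

## 5. Conductances That Decrease

To prove Theorem 1.3, we must verify $(*)$ with simple graphs whose terminals are not adjacent.

This is easy at $(2,0)$. Let $\Lambda$ be a 4-cycle with opposite vertices as terminals, and let $\Lambda^+$ also contain the diagonal joining the other two vertices. The 4-cycle, the 4-cycle with a diagonal, and $K_4$ have $14$, $18$ and $24$ acyclic orientations. By (2.1) and (2.3),
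$$\gamma(\Lambda)=\frac59>\frac12=\gamma(\Lambda^+).$$

For $y>1$, we need positively correlated edges, contrary to the conjecture of Grimmett and Winkler for connected subgraphs. We obtain them by perturbing the uniform spanning tree at a pair of uncorrelated edges.

**Proposition 5.1.** *There is $q_0\in(0,1)$ such that whenever $x\ge1$, $y>1$ and $q<q_0$, some simple graph has two edges that are positively correlated under $\mathbf P_{x,y}$.*

*Proof.* We begin with $x=1$ and small $\eta$, and we allow conductances on the edges.

*Gluing along four vertices.* Let $K$ be a weighted graph with terminals $1,2,3,4$. For a partition $\pi$ of the terminals, put $r(\pi):=4-|\pi|$ and
$$\mathbf k(\pi):=\sum_A\eta^{n(A)}\prod_{g\in A}c_g .$$
Here the sum is over the sets $A$ that connect every vertex to a terminal and induce $\pi$ on the terminals. Glue two such graphs, with vectors $\mathbf k$ and $\mathbf l$, along their terminals. Counting edges shows that the total weight of the connected spanning subgraphs is
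$$B(\mathbf k,\mathbf l):=\sum_{\pi,\sigma}\mathbf k(\pi)\,\mathbf l(\sigma)\,\eta^{r(\pi)+r(\sigma)-3},$$
summed over the pairs $\pi,\sigma$ whose join has one block. Expand this bilinear form as $B_0+\eta B_1+\cdots$.

Let $N$ be the vector that equals $1$ on the three partitions of type $2+2$, equals $-1$ on the four of type $3+1$, and vanishes elsewhere. We claim that
$$\ker B_0=\mathbb RN,\qquad B_1(N,N)=-6. \tag{5.1}$$
The form $B_0$ pairs rank $r$ with rank $3-r$, and it is non-degenerate on ranks 0 and 3. On ranks 1 and 2, it is the $6\times7$ matrix recording whether a cut separates a pair of terminals. The columns of the cuts $\{i\}$ and $\{j\}$, minus the column of $\{i,j\}$, sum to twice the unit vector of the pair $ij$. So the matrix has rank 6. Each pair is separated by two cuts of each type, whence $N$ spans the kernel. Two cuts have a join with one block iff they are distinct, so
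$$B_1(N,N)=\Bigl(\sum_\pi N(\pi)\Bigr)^2-\sum_\pi N(\pi)^2=1-7 .$$
This proves (5.1).

*Edges that the terminals do not see.* Let $e=uv$ be an edge of $K$ between non-terminals. Let $\mathbf k_0$ and $\mathbf k_1$ be the vectors of $K-e$ and $K/e$. Suppose that an electrical current from $u$ to $v$ in $K-e$ puts all four terminals at the same potential. Then the effective resistance $R$ between $u$ and $v$ does not change when terminals are identified.

At $\eta=0$, the number $B_0(\mathbf k_i,\mathbf 1_\sigma)$ is the total weight of the spanning trees of the corresponding graph with each block of $\sigma$ identified. Kirchhoff's formula therefore gives $B_0(\mathbf k_1,\mathbf 1_\sigma)=R\,B_0(\mathbf k_0,\mathbf 1_\sigma)$ for all $\sigma$. By (5.1),
$$\mathbf k_1-R\,\mathbf k_0=\lambda N+O(\eta) \tag{5.2}$$
for some constant $\lambda$. We can find $\lambda$ by evaluating at the partition $13|24$.

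*Two examples.* Let $K-e$ consist of a path $u,u',v',v$ with conductances $4,6,4$, together with the following edges. Terminals 1 and 2 are each joined to $u'$ with conductance 8 and to $v$ with conductance 1. Terminals 3 and 4 are each joined to $v'$ with conductance 8 and to $u$ with conductance 1.

The function with values $8,1,-1,-8$ along the path and $0$ at the terminals is harmonic off $\{u,v\}$. It carries current 44, so $R=16/44=4/11$.

A forest inducing $13|24$ contains two disjoint paths from $\{1,2\}$ to $\{3,4\}$. In $K-e$, one of these uses $u'u$ and the other uses $vv'$. In $K/e$, one uses $u'v'$ and the other passes through the merged vertex. In both cases, the paths cover all vertices and can be assigned to the terminals in two ways. Hence
$$\lambda=2\,(8\cdot6\cdot8)-\frac4{11}\cdot2\,(8\cdot4\cdot1)^2=\frac{256}{11}.$$

Let $K'$ have two non-terminals, joined to each other by an edge $f$ and to each terminal with conductance 1. Denote its vectors by $\mathbf l_0,\mathbf l_1$. By symmetry, (5.2) applies to $f$, with $R'=1/2$. The partition $13|24$ is induced by two forests of $K'-f$ and by none of $K'/f$. Hence $\lambda'=-1$.

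*The correlation.* Glue $K$ to $K'$, giving $e$ and $f$ conductance 1. In the notation of (2.4), we have $Z^{ij}=B(\mathbf k_i,\mathbf l_j)$. Put $\mathbf k':=\mathbf k_1-R\,\mathbf k_0$ and $\mathbf l':=\mathbf l_1-R'\,\mathbf l_0$. Then
$$Z^{00}Z^{11}-Z^{10}Z^{01}=B(\mathbf k_0,\mathbf l_0)\,B(\mathbf k',\mathbf l')-B(\mathbf k',\mathbf l_0)\,B(\mathbf k_0,\mathbf l').$$
By (5.1) and (5.2), both factors of the last product are $O(\eta)$, while
$$B(\mathbf k',\mathbf l')=-6\lambda\lambda'\eta+O(\eta^2).$$
Since $\lambda\lambda'<0$ and $B(\mathbf k_0,\mathbf l_0)$ has a positive limit, $e$ and $f$ are positively correlated for some $\eta_0>0$.

By continuity, they remain so for $0\le\xi<\xi_0$, where we may assume that $q_0:=\xi_0\eta_0<1$. The weight of $A$ is proportional to $q^{k(A)-1}\prod_{g\in A}(\eta c_g)$. So for any $\eta>0$ and $0\le q<q_0$, multiplying all conductances by $\eta_0/\eta$ reproduces one of these measures. The conductances of $e$ and $f$ do not affect the sign of their covariance. Replace the other edges by bundles of paths as in Section 2. ∎

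*Proof of Theorem 1.3.* For $y>1$, take the graph of Proposition 5.1. Delete $e$ to get $\Lambda^+$, and delete $f$ as well to get $\Lambda$. With the endpoints of $e$ as terminals, (2.4) gives $(*)$. We verified $(*)$ at $(2,0)$ above. Now apply Lemma 4.2 and Proposition 4.3. ∎

## 6. Return Probabilities and Other Quantities

Let $\Delta_G$ be the Laplacian of $G$, so that $\sum_vp_t(v;G)=\operatorname{tr}e^{-t\Delta_G}$. If $M$ is obtained from $\Delta_G$ by deleting the rows and columns of $r$ vertices, then Cauchy's interlacing theorem gives
$$\operatorname{tr}e^{-tM}\le\operatorname{tr}e^{-t\Delta_G}\le r+\operatorname{tr}e^{-tM}. \tag{6.1}$$
For Theorem 1.4, a simpler exchange of partners suffices.

*Proof of Theorem 1.4.* Let $X$ have two hubs $h,h'$ and further vertices $z_j,d_j$ for $1\le j\le m$. Its edges are $z_jh$, $z_jh'$ and $d_jh$. Let $X^+$ also contain the edges $z_jd_j$. To **join** two such graphs means to add an edge between their copies of $z_j$ for each $j$.

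Let $H$ be $X$ joined to $X^+$. To form $G$, take one central copy of $X^+$ and join $2n+1$ copies of $X$ to it. Add $n$ pairs of copies of $X^+$, the two members of each pair being joined to each other. Connect each pair to the central copy by one edge between hubs.

Then $G$ has $2n+1$ copies of each of $X$ and $X^+$. Every copy of $X$ is joined to a copy of $X^+$, and every copy of $X^+$ is joined to a graph containing $X$. Thus each vertex of $H$ can be mapped to each of its $2n+1$ namesakes by an embedding, and $G\succcurlyeq H$.

Put
$$M_3:=\begin{pmatrix}2&-1&0\\-1&4&-1\\0&-1&3\end{pmatrix},\qquad M_4:=\begin{pmatrix}2&-1&0&0\\-1&4&-1&0\\0&-1&4&-1\\0&0&-1&2\end{pmatrix}.$$
Deleting the four hubs from $\Delta_H$ leaves $m$ blocks $M_3\oplus(1)$. Deleting all hubs and the central copy from $\Delta_G$ leaves $nm$ blocks $M_4$ and $(2n+1)m$ blocks $(3)\oplus(1)$. By (6.1),
$$\liminf_{n\to\infty}\frac{\operatorname{tr}e^{-t\Delta_G}}{2n+1}-\operatorname{tr}e^{-t\Delta_H}\ge mF(t)-4, \tag{6.2}$$
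where
$$F(t):=\tfrac12\operatorname{tr}e^{-tM_4}+e^{-3t}-\operatorname{tr}e^{-tM_3}.$$
The matrix $M_4$ has the eigenvalue $(5-\sqrt5)/2<1.4$. The leading principal minors of $M_3-1.4I$ are $0.6$, $0.56$ and $0.296$, so all eigenvalues of $M_3$ exceed $1.4$. Hence $F(t)>0$ for all $t$ beyond some $t_0$. For such $t$, take $m$ large and then $n$ large, and recall that $|G|=(2n+1)|H|$.

For general $t>0$, choose an integer $\ell$ with $\ell t>t_0$. Replace every vertex of $G$ and $H$ by $\ell$ vertices and every edge by a complete bipartite graph. This preserves domination. The eigenvalues of each block $M$ become $\ell$ times those of $M$, together with $\ell-1$ copies of $\ell M_{ii}$ for each $i$. The latter cancel in our comparison, because half the diagonal of $M_4$ together with the entry 3 is the diagonal of $M_3$. Thus (6.2) holds with right-hand side $mF(\ell t)-4\ell$, and we conclude as before. ∎

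Two further questions of Lyons (2017) have small counterexamples.

- Domination need not decrease the normalized number of proper colorings. We have $K_{3,n}\succcurlyeq K_{3,3}$ for $n\ge3$. The first graph has at least $3\cdot2^n$ proper 3-colorings, while the second has $42<2^6$.
- Fractional tiling by $H$ need not increase the normalized number of packings by $H$. The line graph of $K_6$ has 15 vertices and exactly six copies of $K_5$, which cover each vertex twice. Any two of them meet, so there are only $7<2^{15/5}$ packings.

Several questions remain. For which $q\in[q_0,1)$ does negative correlation hold? By Theorem 1.1, this decides (1.2) on the part of each such hyperbola where $x\ge2$. Can the restriction $x\ge2$ be removed? Proposition 3.2 loses only a factor $x-1$, which comes from the first vertex of the ordering. Finally, our counterexamples to the return-probability inequality depend on $H$ having parts of different kinds. Does that inequality hold whenever $G\succcurlyeq H$ and $H$ is transitive?
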